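\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\newcommand{\cl}[1]{{\mathcal{#1}}}
\newcommand{\bb}[1]{{\mathbb{#1}}}
\newcommand{\ovltimes}{\,\overline\otimes\,}
\newcommand{\Ad}{\operatorname{Ad}}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\theoremstyle{definition}
\newtheorem{exm}[lem]{Example}
\newtheorem{rem}[lem]{Remark}

\begin{document}

\title{RIGIDITY OF SUBFACTORS AND MASAS\\ ARISING FROM MIXING ACTIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the inclusion $L(G)\subseteq L^\infty(X)\rtimes G$ associated to a free mixing action. This is a singular masa when $G$ is abelian and an irreducible singular subfactor when $G$ is I.C.C. We show that the inclusion determines both the group and the action, among all free actions of all countable groups, whenever $G$ has a central element of infinite order. We also show that this property passes to I.C.C.\ extensions with free abelian quotient. This proves the conjecture of Neshveyev and St\o rmer for every mixing action of a non-torsion abelian group. It also classifies the irreducible subfactors of the hyperfinite factor arising from mixing actions of groups such as $\bb Z\wr\bb Z$, $BS(1,n)$ and the free solvable groups. For arbitrary finitely generated I.C.C.\ groups, we prove that at most countably many mixing actions give the same subfactor. The proofs rest on a zero--one law for the Fourier coefficients of normalizing unitaries.
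\end{abstract}

\section{Introduction}\label{sec1}

The problem addressed in this paper is the following:\ given a free probability measure preserving action of a countable group $G$ on $X$, can the group and the action be recovered from the position of $L(G)$ inside $L^\infty(X)\rtimes G$? We examine this for mixing actions. The answer will be shown to be positive, for all free mixing actions, in two situations. The first is when $G$ has a central element of infinite order. This covers $\bb Z$, all non-torsion abelian groups and all non-trivial torsion free nilpotent groups. The second is when $G$ is reached from such a group by finitely many I.C.C.\ extensions with free abelian quotients. Here $L(G)$ is an irreducible subfactor of infinite index, and the examples include many solvable groups. In both situations every isomorphism onto an inclusion $L(H)\subseteq L^\infty(Y)\rtimes H$ comes from an isomorphism of the groups and a conjugacy of the actions, up to a character and a unitary from $L(H)$. Nothing is assumed about $H$, and its action need only be free. The main technical result is Theorem \ref{thm3.3}, and the principal theorems are Theorems \ref{thm4.3}, \ref{thm5.3}, \ref{thm6.1} and \ref{thm6.2}.

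The study of a subalgebra through its normalizer began with Dixmier, \cite{Dixmier}. For irreducible subfactors it was taken up by Smith, White and Wiggins, \cite{SWW}. They related the normalizers of $N\subseteq M$ to the algebra $N'\cap\langle M,e_N\rangle$, which serves as an analogue of the Puk\'anszky invariant, and they showed that normalizers of subgroup subfactors come from the group. Our inclusions are ones which these invariants see very poorly. Mixing forces $L(G)$ to be singular (see \cite{RSS}), and $L(G)'\cap\langle M,e_{L(G)}\rangle$ depends only on the Koopman representation. The question is whether the inclusion nevertheless retains all of the dynamics. In particular, we would like to know whether its automorphisms, like the normalizers in \cite{SWW}, are only the evident ones.

Neshveyev and St\o rmer, \cite{NS}, conjectured that the action can be recovered when $G$ is abelian and the action is weakly mixing. They proved this under the additional hypothesis that the two Cartan masas are unitarily conjugate. Popa, \cite[Theorem 0.7]{Popa2}, removed that hypothesis for clustering actions of arbitrary groups, a class which contains the Bernoulli shifts, and Boutonnet, \cite{Boutonnet}, dealt with mixing Gaussian actions. Chifan and Das, \cite{CD}, formulated the problem for the irreducible subfactors arising from I.C.C.\ groups. They solved it for non-trivial mixing extensions of free distal actions, and singled out mixing actions as an open case. For some non-amenable groups the answer follows from uniqueness of the Cartan masa, \cite{PV}, but this is of no help in the hyperfinite factor. To our knowledge, there was no infinite amenable group for which all free mixing actions were known to be recoverable.

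The arguments for Bernoulli and Gaussian actions use independence properties much stronger than mixing to show that the canonical unitaries of one group have large Fourier coefficients with respect to the other (see also \cite{Ioana,IPV}). We have only twofold correlations at our disposal, and we proceed differently. If a unitary in $L(G)$ normalizes an abelian algebra close to $L^\infty(X)$, then we show that each of its Fourier coefficients is close to $0$ or to $1$ in modulus. Thus a coefficient which starts at $1$ must remain close to $1$ under any deformation that proceeds by small steps. We take such steps along the powers of a central element, along words in a finite generating set, and through a connected group of characters. The use of deformations, and of mixing to control what escapes to infinity, is in the spirit of Popa's work \cite{Popa1,Popa2}. We also use the averaging technique of Christensen, \cite{Christensen}.

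The paper is arranged as follows. Section \ref{sec2} fixes terminology, quotes two theorems of Popa and records some consequences of mixing. Section \ref{sec3} contains the zero--one law. Section \ref{sec4} treats groups with a central element of infinite order. In Section \ref{sec5} we prove a local rigidity lemma for all I.C.C.\ groups, and deduce that a given subfactor arises from at most countably many mixing actions of finitely generated groups. Section \ref{sec6} proves the extension theorem, assembles the main result and gives examples.

We do not settle the problem for mixing actions of every group, and we do not consider actions which are only weakly mixing. Remark \ref{rem6.6} indicates where the method stops.

\section{Notation and preliminaries}\label{sec2}

Groups are countable and discrete. Each von Neumann algebra carries a faithful normal tracial state $\tau$, and has separable predual unless it is formed from an ultraproduct. Actions preserve $\tau$, and $\bb E_N$ is the trace preserving conditional expectation onto $N$. We fix a free ultrafilter $\omega$ on $\bb N$. For a subalgebra $A$ of an algebra $\cl M$, we write $\Phi_A$ for the expectation onto $A'\cap\cl M$. The element $\Phi_A(x)$ lies in the $\|\cdot\|_2$-closed convex hull of $\{axa^*\colon a\in\cl U(A)\}$.

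Let $P$ be a diffuse subalgebra of a $\mathrm{II}_1$ factor $M$. A \emph{decomposition} of $P\subseteq M$ is a triple $(A,G,u)$ consisting of an abelian subalgebra $A$, a group $G$, and a homomorphism $u\colon G\to\cl U(P)$ which identifies $M$ with the crossed product $A\rtimes G$ by a free action, and $P$ with $L(G)$. Then $A$ is a Cartan masa, and
\begin{equation}\label{eq2.1}
\bb E_A(y)=\tau(y)1,\qquad \bb E_P(a)=\tau(a)1,\qquad y\in P,\ a\in A.
\end{equation}
We write $\sigma_g=\Ad u_g$, and we use the same symbol $\sigma$ for the action in any other decomposition. The decomposition is \emph{mixing} if $\tau(a\sigma_g(a'))\to\tau(a)\tau(a')$ as $g\to\infty$, for $a,a'\in A$.

Two decompositions $(A,G,u)$ and $(B,H,v)$ are \emph{equivalent} if there are a unitary $w\in P$, an isomorphism $\delta\colon G\to H$ and a character $\chi$ of $G$ such that
\begin{equation}\label{eq2.2}
wAw^*=B,\qquad wu_gw^*=\chi(g)v_{\delta(g)},\qquad g\in G.
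\end{equation}
In this case $\Ad w$ is a conjugacy of the two actions. We denote by $\cl R$ the class of infinite groups $G$ with the following property:\ if an inclusion has a mixing decomposition $(A,G,u)$, then all of its decompositions are equivalent.

We will use two results of Popa. The first combines \cite[Theorem 2.1 and Corollary 2.3]{Popa1} with \cite[Theorem A.1]{PopaBetti}, and the second is a case of \cite[Theorem 5.2]{Popa2}.

\begin{thm}\label{thm2.1}
\begin{itemize}
\item[\rm (i)] If two Cartan masas $A$ and $B$ of a $\mathrm{II}_1$ factor $M$ are not conjugate by a unitary of $M$, then there are unitaries $a_n\in A$ such that $\|\bb E_B(xa_ny)\|_2\to0$ for all $x,y\in M$.
\item[\rm (ii)] Two mixing decompositions of $P\subseteq M$ whose Cartan masas are conjugate by a unitary of $M$ are equivalent.
\end{itemize}
\end{thm}

The next lemma is familiar, but we need a version with coefficients. Let $(B,H,v)$ be a mixing decomposition, and let $H$ act on tracial von Neumann algebras $D_n$, $n\ge1$. Put
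\begin{equation}\label{eq2.3}
\cl M=\prod_\omega\big((B\ovltimes D_n)\rtimes H\big),\qquad \cl P=\prod_\omega(D_n\rtimes H),\qquad \cl D=\prod_\omega D_n .
\end{equation}
Then $M\subseteq\cl M$, and $\bb E_{\cl P}$ restricts to $\bb E_P$ on $M$. We say that $\xi\in\cl P$ \emph{escapes} if $\bb E_{\cl D}(\xi v_h^*)=0$ for all $h\in H$. When $D_n=\bb C$ we have $\cl M=M^\omega$ and $\cl P=P^\omega$, and $\xi$ escapes precisely when $\bb E_P(\xi)=0$.

\begin{lem}\label{lem2.2}
If $\xi\in\cl P$ escapes and $x,y\in M$ satisfy $\bb E_P(x)=\bb E_P(y)=0$, then $\bb E_{\cl P}(x\xi y)=0$. Consequently every decomposition of $P\subseteq M$ is mixing.
\end{lem}

\begin{proof}
By approximating first $x$ and then $y$ in $\|\cdot\|_2$, and using the $P$-modularity of $\bb E_{\cl P}$, we may assume that $x,y\in B$ have trace zero. Represent $\xi$ by a bounded sequence $\xi_n=\sum_h\xi_{n,h}v_h$, where $\xi_{n,h}\in D_n$. Then
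\[
\|\bb E_{\cl P}(x\xi y)\|_2^2=\lim_\omega\sum_{h\in H}|\tau(x\sigma_h(y))|^2\,\|\xi_{n,h}\|_2^2 .
\]
This is zero, because $\tau(x\sigma_h(y))\to0$ as $h\to\infty$, while $\lim_\omega\|\xi_{n,h}\|_2=0$ for each $h$.

Now let $(A,G,u)$ be any decomposition and let $g_n\to\infty$ in $G$. Then $(u_{g_n})\in P^\omega$ escapes. If $a,a'\in A$ have trace zero, then $\bb E_P(au_{g_n}a')=\tau(a\sigma_{g_n}(a'))u_{g_n}$, and so $\lim_\omega\tau(a\sigma_{g_n}(a'))=0$. Since the sequence was arbitrary, the action of $G$ is mixing.
\end{proof}

\begin{lem}\label{lem2.3}
Let $(B,H,v)$ be a mixing decomposition, and let $C\ne\bb C1$ be an $H$-invariant von Neumann subalgebra of $B$. Then $C$ is diffuse. If $H$ is I.C.C., then $H$ acts freely on $C$, and so $C'\cap M=B$.
\end{lem}

\begin{proof}
If $q$ is a minimal projection of $C$, then $\tau(q\sigma_h(q))$ takes only the values $0$ and $\tau(q)$, and it tends to $\tau(q)^2$. This forces $q=1$, so $C$ is diffuse.

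For $k\ne e$, let $f_k$ be the largest projection in $C$ under which $\sigma_k$ acts trivially. Its trace depends only on the conjugacy class of $k$, and $\tau(f_k)\le\sum_i\tau(q_i\sigma_k(q_i))$ for each finite partition of unity $\{q_i\}$ in $C$. Letting $k$ tend to infinity within its class gives $\tau(f_k)\le\sum_i\tau(q_i)^2$, which can be made arbitrarily small. Thus the action on $C$ is free, and the last statement follows by examining Fourier coefficients.
\end{proof}

\section{A zero--one law for normalizers}\label{sec3}

We begin with the observation on which the paper is based. It involves no crossed products.

\begin{lem}\label{lem3.1}
Let $A$ be an abelian subalgebra of a tracial von Neumann algebra $\cl M$, and let $y,z\in\cl U(\cl M)$ be such that $yAy^*$ and $zAz^*$ both commute with $A$. If $\Phi_A(y^*z)$ and $\Phi_A(yz^*)$ are scalars, then $|\tau(y^*z)|\in\{0,1\}$.
\end{lem}

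\begin{proof}
For $a\in\cl U(A)$, the operator
\[
y(a\,y^*z\,a^*)z^*=(yay^*)(za^*z^*)
\]
commutes with $A$. Taking convex combinations and limits, we see that
\[
y\,\Phi_A(y^*z)\,z^*=\tau(y^*z)\,yz^*
\]
also commutes with $A$. If $\tau(y^*z)\neq0$, then $yz^*=\Phi_A(yz^*)$ is a scalar unitary, and so $|\tau(y^*z)|=1$.
\end{proof}

The hypothesis on $\Phi_A$ is supplied by mixing.

\begin{lem}\label{lem3.2}
Let $(B,H,v)$ be a mixing decomposition and let $(A,G,u)$ be any decomposition of $P\subseteq M$, possibly the same one. In the notation of \eqref{eq2.3}, $\Phi_A(\xi)=0$ whenever $\xi\in\cl P$ escapes. In particular, $\Phi_A(\xi)=\tau(\xi)1$ for every $\xi\in P^\omega$.
\end{lem}

\begin{proof}
Let $\{q_i\}$ be a finite partition of unity in $A$, and write $q_i=\tau(q_i)1+q_i^0$. By \eqref{eq2.1}, $\bb E_{\cl P}(q_i^0)=0$, and by Lemma \ref{lem2.2}, $\bb E_{\cl P}(q_i^0\xi q_i^0)=0$. Hence
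\[
\|\Phi_A(\xi)\|_2^2\le\Big\|\sum_iq_i\xi q_i\Big\|_2^2=\sum_i\tau(q_i\xi q_i\xi^*)=\|\xi\|_2^2\sum_i\tau(q_i)^2 .
\]
Since $A$ is diffuse, $\Phi_A(\xi)=0$.

For a general $\xi\in P^\omega$, the element $\xi-\bb E_P(\xi)$ escapes. Since $A$ is a masa in $M$, we obtain $\Phi_A(\xi)=\bb E_A(\bb E_P(\xi))=\tau(\xi)1$.
\end{proof}

We say that a sequence of subalgebras $B_n\subseteq M$ \emph{approximates} $B$ if $\|b-\bb E_{B_n}(b)\|_2\to0$ for each $b\in B$.

\begin{thm}\label{thm3.3}
Let $(B,H,v)$ be a mixing decomposition of $P\subseteq M$, and let $B_n\subseteq M$ be abelian subalgebras which approximate $B$. If $y_n\in\cl U(P)$ normalizes $B_n$ and $h_n\in H$, then
\[
\lim_\omega|\tau(y_nv_{h_n}^*)|\in\{0,1\}.
\]
\end{thm}

\begin{proof}
Put $y=(y_n)$ and $z=(v_{h_n})$ in $P^\omega$. The abelian algebra $\prod_\omega B_n$ contains both $B$ and $yBy^*$, while $B^\omega$ contains both $B$ and $zBz^*$. The result now follows from Lemmas \ref{lem3.1} and \ref{lem3.2}.
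\end{proof}

Lemma \ref{lem3.1} also identifies the normalizers of a Cartan masa which lie in the group algebra.

\begin{cor}\label{cor3.4}
Let $(B,H,v)$ be a decomposition of $P\subseteq M$. Each unitary $y\in P$ which normalizes $B$ is a scalar multiple of some $v_h$. Consequently a decomposition $(A,G,u)$ is equivalent to $(B,H,v)$ as soon as $wAw^*=B$ for some $w\in\cl U(P)$.
\end{cor}

\begin{proof}
By \eqref{eq2.1} and Lemma \ref{lem3.1}, applied in $M$, each Fourier coefficient of $y$ has modulus $0$ or $1$. This gives the first statement. For the second, we obtain $wu_gw^*=\chi(g)v_{\delta(g)}$, where $\chi$ is a character and $\delta$ is an injective homomorphism. Since the unitaries $u_g$ generate $P$, the map $\delta$ is onto.
\end{proof}

\section{Central elements of infinite order}\label{sec4}

Throughout this section, $(A,G,u)$ is a mixing decomposition of $P\subseteq M$, and $G$ has a central element of infinite order. We denote the corresponding unitary by $z$. Thus $z$ lies in the center $Z(P)$, it normalizes $A$, and $z^k\to0$ weakly. Let $(B,H,v)$ be a second decomposition, which is mixing by Lemma \ref{lem2.2}. Our aim is to show that the Fourier expansions of the powers $z^k$ with respect to $H$ do not spread out.

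Let $F$ be the normal subgroup of $H$ consisting of the elements with finite conjugacy class. It is amenable, and $Z(P)\subseteq L(F)$. For $x\in F$, the element $\bb E_{Z(P)}(v_x)$ is the average of $v_y$ over the conjugacy class of $x$. These averages span a dense subspace of a separable abelian $C^*$-algebra $\cl Z\subseteq C^*_r(F)$, whose weak closure is $Z(P)$. Let $T$ be the spectrum of $\cl Z$. The trace gives a probability measure $\mu$ on $T$ with full support.

Each $t\in T$ defines an $H$-invariant tracial state $t\circ\bb E_{Z(P)}$ on $C_r^*(F)$, and we write $\phi_t(x)$ for its value at $v_x$. By amenability there is a point $t_0\in T$ with $\phi_{t_0}\equiv1$. Let $\rho_t$ be the GNS representation of $F$ associated to $\phi_t$, and put $D_t=\rho_t(F)''$. Then $H$ acts on $D_t$ by $\rho_t(x)\mapsto\rho_t(hxh^{-1})$. This action is ergodic, because the average of $\rho_t(x)$ over its orbit is the image of an element of $\cl Z$, and $\cl Z$ is represented by scalars.

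Put $M_F=B\rtimes F$. The formulas
\begin{equation}\label{eq4.1}
\gamma_t(b)=b,\qquad \gamma_t(v_x)=\rho_t(x)^*v_x,\qquad b\in B,\ x\in F,
\end{equation}
define a trace preserving embedding of $M_F$ into $(B\ovltimes D_t)\rtimes H$. Indeed,
\[
\rho_t(x)^*v_x\,\rho_t(y)^*v_y=\rho_t(x)^*\rho_t(xyx^{-1})^*v_{xy}=\rho_t(xy)^*v_{xy},\qquad x,y\in F,
\]
and the remaining relations are immediate. The map $\gamma_t$ commutes with $\Ad v_h$ for each $h\in H$, and $\|\gamma_t(y)-y\|_2\to0$ as $t\to t_0$ for each $y\in M_F$. (When $H$ is abelian, $T$ is the dual group and $\gamma$ is essentially the dual action.)

Define conjugation invariant probability measures $\nu_k$ on $F$, and functions $f_k$ on $T$, by
\begin{equation}\label{eq4.2}
\nu_k(x)=|\tau(z^kv_x^*)|^2,\qquad f_k(t)=\tau(\gamma_t(z^k)^*z^k)=\sum_{x\in F}\nu_k(x)\phi_t(x).
\end{equation}

\begin{lem}\label{lem4.1}
With this notation, $\inf_{k\ge0}|f_k(t)|\to1$ as $t\to t_0$.
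\end{lem}

\begin{proof}
Suppose not. Then there are $\varepsilon\in(0,1)$ and $t_n\to t_0$ with $\inf_k|f_k(t_n)|<1-\varepsilon$. We have $f_0=1$ and
\[
|f_{k+1}(t)-f_k(t)|\le\|\gamma_t(z)-z\|_2,\qquad k\ge0.
\]
So, if $k_n$ is the first integer with $|f_{k_n}(t_n)|<1-\varepsilon$, then
\begin{equation}\label{eq4.3}
\lim_{n\to\infty}|f_{k_n}(t_n)|=1-\varepsilon .
\end{equation}
Form the algebras of \eqref{eq2.3} with $D_n=D_{t_n}$, and consider the unitaries $U=(z^{k_n})$ and $Y=(\gamma_{t_n}(z^{k_n}))$ in $\cl P$. We will show that Lemma \ref{lem3.1} applies to them.

Clearly $UAU^*\subseteq A^\omega$ commutes with $A$. The maps $\gamma_{t_n}$ give a trace preserving embedding $\gamma\colon M_F^\omega\to\cl M$, which is the identity on $M_F$ and commutes with each $\Ad v_h$. The spaces $v_hM_F^\omega$, for $h$ in a transversal of $H/F$, are pairwise orthogonal and span a $*$-subalgebra of $M^\omega$. On this subalgebra, $v_hy\mapsto v_h\gamma(y)$ defines a trace preserving $*$-homomorphism. It therefore extends to the von Neumann algebra generated by $M$ and $M_F^\omega$. The extension fixes $M$ pointwise and sends $U$ to $Y$. Hence $YAY^*$ also commutes with $A$.

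Now let $\xi$ be either $Y^*U$ or $YU^*$. Each term $\xi_n$ of the sequence defining $\xi$ commutes with $P$, since $z$ is central in $P$ and $\gamma_{t_n}$ commutes with each $\Ad v_h$. Thus $\bb E_{D_n}(\xi_n)$ is $H$-invariant, and ergodicity gives
\begin{equation}\label{eq4.4}
\bb E_{\cl D}(\xi)=\tau(\xi)1.
\end{equation}
Let $\xi_0$ be the expectation of $\xi$ onto the algebra generated by $\cl D$ and $P$. Then $\xi-\xi_0$ escapes, so by Lemma \ref{lem3.2},
\[
\eta:=\Phi_A(\xi)=\Phi_A(\xi_0)\in(M\cup\cl D)''=(B\ovltimes\cl D)\rtimes H .
\]
Each $u_g$ normalizes $A$ and commutes with $\xi$, so it commutes with $\eta$. Hence $\eta$ commutes with $M$. Freeness of the action on $B$ now gives $\eta\in B\ovltimes\cl D$. Since $\eta$ is $H$-invariant and the action on $B$ is mixing, we have $\eta\in\cl D$. By \eqref{eq4.4},
\[
\|\eta\|_2^2=\tau(\eta^*\xi)=\tau(\eta^*\bb E_{\cl D}(\xi))=|\tau(\eta)|^2,
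\]
so $\eta$ is a scalar.

Lemma \ref{lem3.1} now gives $|\tau(Y^*U)|\in\{0,1\}$, contradicting \eqref{eq4.3}.
\end{proof}

\begin{lem}\label{lem4.2}
There are elements $x_k\in F$ such that $\{z^kv_{x_k}^*\colon k\ge0\}$ is relatively compact for $\|\cdot\|_2$.
\end{lem}

\begin{proof}
The element $\sum_x\nu_k(x)v_x$ lies in $\cl Z$, and its value at $t$ is $f_k(t)$. Hence
\begin{equation}\label{eq4.5}
|f_k(t)|^2=\sum_{x,y\in F}\nu_k(x)\nu_k(y)\phi_t(xy^{-1}).
\end{equation}
Given $\varepsilon\in(0,1)$, Lemma \ref{lem4.1} provides an open neighborhood $\cl O$ of $t_0$ on which $|f_k|\ge1-\varepsilon$ for all $k$. Let $q\in Z(P)$ be the corresponding non-zero projection. The function
\[
\psi(x)=\frac1{\mu(\cl O)}\int_{\cl O}\phi_t(x)\,d\mu(t)=\frac{\tau(qv_x)}{\tau(q)}
\]
is bounded by $1$ and is square summable, so the set $S_\varepsilon=\{x\in F\colon|\psi(x)|\ge1/2\}$ is finite. Averaging \eqref{eq4.5} over $\cl O$ gives
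\[
1-2\varepsilon\le1-\tfrac12(\nu_k\times\nu_k)\{(x,y)\colon xy^{-1}\notin S_\varepsilon\},
\]
which is to say that
\begin{equation}\label{eq4.6}
\sum_{y\in F}\nu_k(y)\,\nu_k(F\setminus S_\varepsilon y)\le4\varepsilon,\qquad k\ge0.
\end{equation}

Taking $\varepsilon=1/8$, we find $x_k\in F$ with $\nu_k(x_k)\ge c$, where $c=(2|S_{1/8}|)^{-1}$. For general $\varepsilon$, \eqref{eq4.6} then gives $\nu_k(F\setminus S_\varepsilon x_k)\le4\varepsilon/c$. Thus every $z^kv_{x_k}^*$ lies within $(4\varepsilon/c)^{1/2}$ of the finite dimensional space spanned by $\{v_x\colon x\in S_\varepsilon\}$, and the result follows.
\end{proof}

We now come to the first of the main theorems. The last part of its proof is Popa's mixing argument, \cite[Section 3]{Popa1}, applied to a bimodule inside $L^2(M^\omega)$.

\begin{thm}\label{thm4.3}
Every group with a central element of infinite order belongs to $\cl R$.
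\end{thm}

\begin{proof}
We keep the notation above. By Theorem \ref{thm2.1} (ii), it suffices to show that $A$ and $B$ are conjugate by a unitary of $M$.

Put $U=(z^k)_k$ and $V=(v_{x_k})_k$ in $P^\omega$. By Lemma \ref{lem4.2}, $U=pV$ for a unitary $p\in P$. Since $\bb E_P(U)=0$, we have $\bb E_P(V)=0$, and so $x_k$ leaves each finite set along $\omega$.

As $U$ commutes with $P$, both $Vv_hV^*=p^*v_hp$ and $V^*v_hV=pv_hp^*$ lie in $P$. A sequence of group unitaries is either constant on a set in $\omega$ or orthogonal to $P$. Hence there is an automorphism $\theta$ of $H$ with $Vv_hV^*=v_{\theta(h)}$.

For $b\in B$, write $b^\sharp=VbV^*\in B^\omega$. Then $v_hb^\sharp v_h^*=\sigma_{\theta^{-1}(h)}(b)^\sharp$, and mixing gives $\bb E_M(b^\sharp)=\tau(b)1$. It follows that
\begin{equation}\label{eq4.7}
\bb E_M(b_1^\sharp\,y\,b_2^\sharp)=\sum_{h\in H}\tau\big(b_1\sigma_{\theta^{-1}(h)}(b_2)\big)\,\bb E_B(yv_h^*)v_h,\qquad b_1,b_2\in B,\ y\in M.
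\end{equation}

Let $\cl E$ be the closed span in $L^2(M^\omega)$ of the vectors $b^\sharp y$, where $y\in M$, $b\in B$ and $\tau(b)=0$. Choose a non-zero $a\in A$ with $\tau(a)=0$. Since $\bb E_P(a)=0$, all Fourier coefficients of $a$ in $B\rtimes H$ have trace zero. Thus the non-zero vector $\xi=VaV^*$ lies in $\cl E$. Moreover, $\xi=p^*(UaU^*)p$ commutes with $p^*Ap$.

Suppose that $A$ and $B$ are not unitarily conjugate. By Theorem \ref{thm2.1} (i), there are unitaries $a_n\in p^*Ap$ with $\|\bb E_B(a_nv_h^*)\|_2\to0$ for each $h$. If $b_1$ and $b_2$ have trace zero, then \eqref{eq4.7} and mixing give $\|\bb E_M((b_2^*)^\sharp a_nb_1^\sharp)\|_2\to0$. Therefore, for $y_1,y_2\in M$,
\[
\langle a_n(b_1^\sharp y_1)a_n^*,\,b_2^\sharp y_2\rangle=\tau\big(y_2^*\,\bb E_M((b_2^*)^\sharp a_nb_1^\sharp)\,y_1a_n^*\big)\to0 .
\]
By density, $\langle a_n\xi a_n^*,\xi\rangle\to0$. This is impossible since $a_n\xi a_n^*=\xi$, and the proof is complete.
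\end{proof}

\section{Local rigidity for I.C.C.\ groups}\label{sec5}

From now on $P$ is a factor, so that all the groups occurring in decompositions are I.C.C.\ and $P\subseteq M$ is an irreducible subfactor. The first lemma locates certain abelian subalgebras which are normalized by the group.

\begin{lem}\label{lem5.1}
Let $(B,H,v)$ be a mixing decomposition with $H$ I.C.C., and let $C\subseteq M$ be an abelian von Neumann subalgebra normalized by each $v_h$. If $\bb E_B(C)\ne\bb C1$, then $C\subseteq B$.
\end{lem}

\begin{proof}
A group is not a finite union of cosets of subgroups of infinite index, \cite{Neumann}. So for each finite set $S\subseteq H\setminus\{e\}$ there is $h\in H$ with $hSh^{-1}\cap S=\emptyset$. Hence we may choose $h_n\in H$ so that both $h_nkh_n^{-1}$ and $h_n^{-1}kh_n$ tend to infinity for every $k\ne e$.

Put $V=(v_{h_n})$, and let $\cl N=B^\omega\rtimes H$ be the subalgebra of $M^\omega$ generated by $B^\omega$ and $P$. If $b\in B$ and $k\ne e$, then $Vbv_kV^*$ is orthogonal to $\cl N$. Therefore
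\[
\bb E_{\cl N}(VyV^*)=V\bb E_B(y)V^*,\qquad y\in M.
\]
For $y\in C$, the element $VyV^*\in C^\omega$ commutes with $C\subseteq\cl N$, and so the same is true of $V\bb E_B(y)V^*$. Thus $VDV^*$ commutes with $C$, where $D$ is the von Neumann algebra generated by $\bb E_B(C)$. This algebra is $H$-invariant, so it is diffuse by Lemma \ref{lem2.3}.

Let $\{q_i\}$ be a finite partition of unity in $D$, and put $e_i=Vq_iV^*$. If $c=\sum_kc_kv_k\in C$, then $c=\sum_ie_ice_i$, and so $c_k=c_k\sum_ie_i\sigma_k(e_i)$. For $k\ne e$, the projection $\sum_ie_i\sigma_k(e_i)$ has trace
\[
\lim_\omega\sum_i\tau\big(q_i\,\sigma_{h_n^{-1}kh_n}(q_i)\big)=\sum_i\tau(q_i)^2 .
\]
Hence $\|c_k\|_2^2\le\|c\|^2\sum_i\tau(q_i)^2$. Since $D$ is diffuse, $c_k=0$ for $k\neq e$, and so $c\in B$.
\end{proof}

\begin{lem}\label{lem5.2}
Let $(B,H,v)$ be a mixing decomposition with $H$ I.C.C. Let $B_n$ be masas in $M$ which approximate $B$, and let $v^{(n)}\colon H\to\cl U(P)$ be homomorphisms whose ranges normalize $B_n$. Suppose that
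\[
\lim_{n\to\infty}\ \inf_{h\in H}|\tau(v^{(n)}_hv_h^*)|=1 .
\]
Then, for all large $n$, there are unitaries $w_n\in P$ and characters $\chi_n$ of $H$ such that $\|w_n-1\|_2\to0$ and
\[
B_n=w_nBw_n^*,\qquad v_h^{(n)}=\chi_n(h)\,w_nv_hw_n^*,\qquad h\in H.
\]
\end{lem}

\begin{proof}
Define a unitary representation of $H$ on $L^2(P)$ by $\pi_n(h)\xi=v_h^{(n)}\xi v_h^*$, and let $e_0$ be the projection onto the scalars. In the Hilbert--Schmidt norm,
\[
\|\pi_n(h)e_0\pi_n(h)^*-e_0\|^2_{HS}=2\big(1-|\tau(v^{(n)}_hv_h^*)|^2\big),
\]
which tends to zero uniformly in $h$. Let $R_n$ be the element of minimal Hilbert--Schmidt norm in the closed convex hull of these conjugates of $e_0$. It is positive, it commutes with $\pi_n(H)$, and $\|R_n-e_0\|\to0$.

For large $n$, the largest eigenvalue of $R_n$ is therefore simple, and it has a unit eigenvector $w_n$ with $\|w_n-1\|_2\to0$. By simplicity of the eigenvalue, $v_h^{(n)}w_n=\chi_n(h)w_nv_h$ for a character $\chi_n$. Then $w_n^*w_n\in L^1(P)$ commutes with every $v_h$, so it is $1$. Thus $w_n$ is a unitary in $P$.

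The masa $C_n=w_n^*B_nw_n$ is normalized by each $v_h$. Since the algebras $C_n$ approximate $B$, we have $\bb E_B(C_n)\ne\bb C1$ for large $n$. Lemma \ref{lem5.1} gives $C_n\subseteq B$, and maximality gives equality.
\end{proof}

These lemmas already yield a result for all finitely generated I.C.C.\ groups, whether or not they are amenable or have property (T). Separability arguments of the following kind go back to Connes, \cite{ConnesT}.

\begin{thm}\label{thm5.3}
An inclusion $P\subseteq M$ of $\mathrm{II}_1$ factors has at most countably many inequivalent mixing decompositions with finitely generated groups.
\end{thm}

\begin{proof}
Suppose not. Then, for some $d$, there are uncountably many inequivalent mixing decompositions whose groups have $d$ generators. To each of these we assign a $(d+1)$-tuple of unitaries:\ one which generates the Cartan masa, followed by the $d$ generators of the group. By separability of $L^2(M)$, the tuple of one decomposition $(B,H,v)$ is the $\|\cdot\|_2$-limit of the tuples of a sequence of others, with Cartan masas $B_n$ and groups $H_n$. In particular, the algebras $B_n$ approximate $B$.

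For $x$ in the free group $\bb F_d$, let $v(x)$ and $v_n(x)$ be the unitaries obtained by evaluating $x$ on the generators of $H$ and of $H_n$. Put $r_n(x)=|\tau(v_n(x)v(x)^*)|$. Then $r_n(e)=1$, and there are numbers $\varepsilon_n\to0$ such that $|r_n(xy)-r_n(x)|\le\varepsilon_n$ whenever $x\in\bb F_d$ and $y$ is a generator or its inverse.

We claim that $\inf_xr_n(x)\to1$. Otherwise there is $\varepsilon\in(0,1)$ such that, along a subsequence, we can choose a shortest word $x_n$ with $r_n(x_n)<1-\varepsilon$. Then $r_n(x_n)\to1-\varepsilon$, contrary to Theorem \ref{thm3.3}.

Thus $r_n$ does not vanish when $n$ is large. Since a non-trivial group element has trace zero, it follows that $v(x)=1$ if and only if $v_n(x)=1$. So $v(x)\mapsto v_n(x)$ is an isomorphism of $H$ onto $H_n$ which satisfies the hypotheses of Lemma \ref{lem5.2}. The two decompositions are then equivalent, a contradiction.
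\end{proof}

\section{Extensions}\label{sec6}

When $G$ has a free abelian quotient, the dual action provides a connected family of decompositions. Local rigidity shows that they are all equivalent, and this enables us to pass to the kernel.

\begin{thm}\label{thm6.1}
Let $G$ be an I.C.C.\ group with a normal subgroup $G_1$ such that $G/G_1$ is free abelian, of finite or infinite rank. If $G_1\in\cl R$, then $G\in\cl R$.
\end{thm}

\begin{proof}
Let $(A,G,u)$ be a mixing decomposition of $P\subseteq M$, and let $(B,H,v)$ be another decomposition. Then $H$ is I.C.C., and its action is mixing by Lemma \ref{lem2.2}. Put $Q=G/G_1$. The dual group $K$ of $Q$ is a product of circles, so it is compact and connected, and it has a basis of connected neighborhoods of $1$. It acts continuously on $M$, preserving $P$, by
\[
\gamma_s(au_g)=s(gG_1)\,au_g,\qquad a\in A,\ g\in G,\ s\in K .
\]
The proof has four steps.

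\medskip
\noindent\emph{Step 1. The form of $\gamma_s$ in the second decomposition.}
We claim that
\begin{equation}\label{eq6.1}
\lim_{s\to1}\ \inf_{h\in H}|\tau(\gamma_s(v_h)v_h^*)|=1 .
\end{equation}
If this fails, then the intermediate value theorem, applied on small connected neighborhoods of $1$, gives $\varepsilon\in(0,1)$, $s_n\to1$ and $h_n\in H$ with $|\tau(\gamma_{s_n}(v_{h_n})v_{h_n}^*)|=1-\varepsilon$. This contradicts Theorem \ref{thm3.3}, applied with $B_n=\gamma_{s_n}(B)$.

Let $\cl S$ be the group of automorphisms $\beta$ of $M$ such that $\beta(B)=B$ and $\beta(v_h)\in\bb Tv_h$ for all $h\in H$. By \eqref{eq6.1} and Lemma \ref{lem5.2}, for $s$ near $1$ we have
\begin{equation}\label{eq6.2}
\gamma_s=\Ad w_s\circ\beta_s,\qquad w_s\in\cl U(P),\quad\beta_s\in\cl S,
\end{equation}
where $w_s\to1$ as $s\to1$. The automorphisms of this form constitute a group, and $K$ is connected, so \eqref{eq6.2} holds for all $s\in K$.

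If $w\in\cl U(P)$ satisfies $wv_hw^*\in\bb Tv_h$ for all $h$, then the moduli of its Fourier coefficients are constant on conjugacy classes, and so $w$ is a scalar. Thus $\beta_s$ is unique, and $w_s$ is unique up to a scalar. It follows that $s\mapsto\beta_s$ is a continuous action of $K$. By duality there is a homomorphism $\pi\colon H\to Q$ with
\[
\beta_s(v_h)=s(\pi(h))\,v_h,\qquad h\in H,\ s\in K.
\]
If $s$ annihilates $\pi(H)$, then $\gamma_s$ is inner on $P$. The argument just given, applied to $G$, shows that $s=1$. Hence $\pi$ is onto.

\medskip
\noindent\emph{Step 2. Removal of the unitaries $w_s$.}
The pairs $(s,w)$ with $\gamma_s=\Ad w\circ\beta_s$ form a compact group under the product $(s,w)(s',w')=(ss',w\beta_s(w'))$. This group is a central extension of $K$ by $\bb T$. Its commutator defines a continuous homomorphism from the connected group $K$ to the discrete group $Q$, and so is trivial. The extension is therefore abelian, and it splits. Thus we may choose $w_s$ continuously so that $w_{ss'}=w_s\beta_s(w_{s'})$.

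Following Connes, \cite{ConnesIII}, we let $K$ act on $\bb M_2(P)$ by
\[
\begin{pmatrix}y_{11}&y_{12}\\ y_{21}&y_{22}\end{pmatrix}\mapsto
\begin{pmatrix}\gamma_s(y_{11})&w_s\beta_s(y_{12})\\ \beta_s(y_{21})w_s^*&\beta_s(y_{22})\end{pmatrix}.
\]
Let $\cl F$ be the fixed point algebra, which contains the matrix units $e_{11}$ and $e_{22}$. For each $q\in Q$, choose $g\in G$ and $h\in H$ with image $q$, and put $U_q=\operatorname{diag}(u_g,v_h)$. This is a unitary eigenvector for the character $q$ of $K$. So the unitaries $U_q$ normalize $\cl F$, and together with $\cl F$ they generate $\bb M_2(P)$.

Each $U_q$ commutes with $e_{11}$, and hence with the center-valued trace of $e_{11}$ in $\cl F$. This center-valued trace is then central in the factor $\bb M_2(P)$, so it equals $1/2$. Thus $e_{11}$ and $e_{22}$ are equivalent in $\cl F$, which gives a unitary $W\in P$ with $w_s\beta_s(W)=W$ for all $s$. Then $\gamma_s\circ\Ad W=\Ad W\circ\beta_s$. After replacing the second decomposition by its conjugate under $W$, we may assume that
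\begin{equation}\label{eq6.3}
\gamma_s(B)=B,\qquad\gamma_s(v_h)=s(\pi(h))\,v_h,\qquad h\in H,\ s\in K.
\end{equation}

\medskip
\noindent\emph{Step 3. A smaller inclusion with two decompositions.}
By \eqref{eq6.3}, the restriction of $\gamma_s$ to $B$ commutes with the action of $H$. So
\[
\Delta_s(bv_h)=\gamma_s(b)v_h,\qquad b\in B,\ h\in H,
\]
defines a continuous action of $K$ on $M$, which commutes with $\gamma$ and fixes $P$ pointwise. The masa $\Delta_s(A)$ is normalized by each $u_g$, and $\bb E_A(\Delta_s(A))\ne\bb C1$ when $s$ is near $1$. By Lemma \ref{lem5.1}, $\Delta_s(A)=A$ for these $s$, and hence for all $s\in K$.

Let $A_1$ and $B_1$ be the fixed point algebras of $\Delta$ in $A$ and in $B$. Then
\begin{equation}\label{eq6.4}
M^\Delta=A_1\rtimes G=B_1\rtimes H .
\end{equation}
If $B_1$ were trivial, then $L^2(B)$ would be the sum of one dimensional eigenspaces for $\Delta$. Each of these is $H$-invariant, which is incompatible with mixing. Thus $B_1\ne\bb C1$, and \eqref{eq6.4} shows that $A_1\ne\bb C1$. By Lemma \ref{lem2.3}, the actions of $G$ on $A_1$ and of $H$ on $B_1$ are free.

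The action $\gamma$ fixes $A_1$ and $B_1$ pointwise. Put $H_1=\ker\pi$, and take the fixed points of $\gamma$ in \eqref{eq6.4} and in $P$. The result is
\begin{equation}\label{eq6.5}
M_1:=A_1\rtimes G_1=B_1\rtimes H_1,\qquad P_1:=L(G_1)=L(H_1).
\end{equation}
Since $G_1$ is infinite, its action on $A_1$ is free and mixing. So $M_1$ is a $\mathrm{II}_1$ factor, and \eqref{eq6.5} gives two decompositions of $P_1\subseteq M_1$, the first of which is mixing.

\medskip
\noindent\emph{Step 4. Conclusion.}
Since $G_1\in\cl R$, there is a unitary $w\in P_1$ with $wA_1w^*=B_1$. Taking relative commutants in $M$ and using Lemma \ref{lem2.3}, we obtain $wAw^*=B$. Corollary \ref{cor3.4} completes the proof.
\end{proof}

Theorems \ref{thm4.3} and \ref{thm6.1} combine to give the main result.

\begin{thm}\label{thm6.2}
Let $G=G_0\supseteq G_1\supseteq\cdots\supseteq G_n$ be a chain of groups, each normal in its predecessor, where $n\ge0$. Suppose that $G_i$ is I.C.C.\ and $G_i/G_{i+1}$ is free abelian for $i<n$, and that $G_n$ has a central element of infinite order. Let $G\curvearrowright X$ be a free mixing probability measure preserving action, and let $H\curvearrowright Y$ be any free probability measure preserving action of any countable group. If
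\[
\Theta\colon L^\infty(X)\rtimes G\to L^\infty(Y)\rtimes H
\]
is a $*$-isomorphism with $\Theta(L(G))=L(H)$, then there are a unitary $w\in L(H)$, a character $\chi$ of $G$, an isomorphism $\delta\colon G\to H$ and a trace preserving isomorphism $\alpha\colon L^\infty(X)\to L^\infty(Y)$ such that $\alpha\circ\sigma_g=\sigma_{\delta(g)}\circ\alpha$ and
\[
w\,\Theta(au_g)\,w^*=\chi(g)\,\alpha(a)\,v_{\delta(g)},\qquad a\in L^\infty(X),\ g\in G.
\]
\end{thm}

\begin{proof}
By Theorem \ref{thm4.3}, $G_n\in\cl R$, and $n$ applications of Theorem \ref{thm6.1} give $G\in\cl R$. Use $\Theta$ to identify the two inclusions. The conclusion is then \eqref{eq2.2}, with $\alpha$ the restriction of $\Ad w\circ\Theta$ to $L^\infty(X)$.
\end{proof}

Taking the two actions to be equal determines all automorphisms of $L^\infty(X)\rtimes G$ which preserve $L(G)$. They are generated by the unitaries of $L(G)$, the characters of $G$, and the normalizer of the action in $\mathrm{Aut}(X)$. The abelian case deserves a separate statement.

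\begin{cor}\label{cor6.3}
The conjecture of Neshveyev and St\o rmer holds for every free mixing action of an abelian group which is not a torsion group. In particular, the singular masas in the hyperfinite $\mathrm{II}_1$ factor arising from two mixing transformations $S$ and $T$ are conjugate by an automorphism if and only if $S$ is conjugate to $T$ or to $T^{-1}$.
\end{cor}

\begin{proof}
This is the case $n=0$ of Theorem \ref{thm6.2}, together with the fact that the only automorphisms of $\bb Z$ are $\pm1$. Conversely, a conjugacy of $S$ with $T^{\pm1}$ induces an isomorphism of the inclusions.
\end{proof}

\begin{exm}\label{exm6.4}
The time one map of the horocycle flow of a compact oriented hyperbolic surface is mixing with countable Lebesgue spectrum. The resulting masas therefore all have Puk\'anszky invariant $\{\infty\}$, and all give the same bimodule. By the rigidity theorems of Ratner and Witte, \cite{Ratner,Witte}, Corollary \ref{cor6.3} shows that the masa nevertheless determines the surface up to isometry.
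\end{exm}

\begin{exm}\label{exm6.5}
The case $n=0$ of Theorem \ref{thm6.2} covers the infinite finitely generated nilpotent groups, the braid groups, and $\bb Z\times\Gamma$ for an arbitrary group $\Gamma$.

The case $n=1$ covers every I.C.C.\ extension of a non-trivial torsion free nilpotent group with free abelian quotient. Examples are $\bb Z\wr\bb Z$, the Baumslag--Solitar groups $BS(1,m)$ for $m\ge2$, the group $\bb Q\rtimes\bb Q_{>0}$, and $\bb Z^2\rtimes\bb Z$ for a hyperbolic matrix. Longer chains give the free solvable groups and the iterated wreath products $(\cdots(\bb Z\wr\bb Z)\cdots)\wr\bb Z$. For each of these I.C.C.\ groups, mixing actions produce irreducible singular subfactors of the hyperfinite $\mathrm{II}_1$ factor. Two such subfactors are isomorphic only when the groups are isomorphic and the actions are conjugate.

Every infinite polycyclic group, and every infinite finitely generated solvable subgroup of $GL_m(\bb C)$, has a subgroup of finite index to which Theorem \ref{thm6.2} applies. Indeed, such a group has a subgroup $G$ of finite index which is an extension of a torsion free nilpotent group with free abelian quotient. If $G$ is I.C.C., then we are in the case $n=1$. Otherwise some non-trivial element has a centralizer of finite index in $G$, and this centralizer falls under the case $n=0$.
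\end{exm}

\begin{rem}\label{rem6.6}
Theorem \ref{thm3.3} holds for mixing actions of all groups, but to exploit it we need a way of moving in small steps. We have no such device for abelian torsion groups. For finitely generated I.C.C.\ groups with finite abelianization we obtain only the countability statement of Theorem \ref{thm5.3}. We do not know whether every infinite group belongs to $\cl R$.
\end{rem}

\end{document}
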